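# Complemented subspaces of $L_p$: failure of unconditional bases, and continuum many isomorphism types

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $1<p<\infty$, $p\ne2$. We construct a complemented subspace of $L_p[0,1]$ with no unconditional basis. It has no unconditional finite-dimensional decomposition, is not isomorphic to a Banach lattice, and is not isomorphic to its square. The obstruction is a Chern number, which we show to be an isomorphic invariant. We also prove that $L_p[0,1]$ has exactly $2^{\aleph_0}$ complemented subspaces up to isomorphism.

## 1. Introduction

Write $L_p=L_p[0,1]$, with $1<p<\infty$ and $p\neq2$. Up to isomorphism, the infinite-dimensional complemented subspaces of $L_p$ are $\ell_2$ and the separable $\mathcal L_p$-spaces [LR]. We answer two long-standing questions about them; see [AO] for background.

**Does every complemented subspace of $L_p$ have an unconditional basis?** Johnson, Rosenthal and Zippin [JRZ] proved in 1971 that it has a Schauder basis. The answer is positive for complemented subspaces of $\ell_p\oplus\ell_2$ [EW] and of $\ell_p(\ell_2)$ [Od].

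**How many complemented subspaces are there?** After Rosenthal's discovery of $X_p$ [Ro], Schechtman [Sc] found infinitely many isomorphism types. Bourgain, Rosenthal and Schechtman [BRS] found $\aleph_1$ in 1981. Their spaces $R^p_\alpha$ were classified by Alspach [Al]. Konstantos and Motakis [KM1, KM2] studied their bases and operators, and [KMS] extends the construction to other function spaces. To my knowledge, $\aleph_1$ has remained the best lower bound. Johnson and Schechtman [JS] found $2^{2^{\aleph_0}}$ closed ideals of operators on $L_p$, but noted that they obtained no new complemented subspaces.

Our results hold over both the real and the complex scalars.

**Theorem A.** *There is an orthogonal projection $\Pi$ on $L_2$, bounded on $L_p$ for all $1<p<\infty$, such that for every $p\ne2$ the space $X=\Pi(L_p)$ has the following properties.*

1. *$X$ has no unconditional finite-dimensional decomposition (UFDD). In particular, it has no unconditional basis.*
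2. *$X$ is not isomorphic to a Banach lattice.*
3. *The spaces $X,X^2,X^3,\dots$ are pairwise non-isomorphic, although each is isomorphic to a complemented subspace of every other.*

**Theorem B.** *Let $1<p<\infty$, $p\ne2$. There are complemented subspaces $Z_A$ of $L_p$ with unconditional bases, indexed by the infinite sets $A\subset\mathbb N$, such that $Z_A$ is isomorphic to a complemented subspace of $Z_B$ if and only if $A\setminus B$ is finite. Hence $L_p$ has exactly $2^{\aleph_0}$ complemented subspaces up to isomorphism.*

Theorem A also gives negative answers, inside $L_p$, to the complemented subspace problems for spaces with an unconditional basis and for separable Banach lattices. For lattices, a non-separable counterexample is due to de Hevia, Martínez-Cervantes, Salguero-Alarcón and Tradacete. The 2025 survey [HT] describes it and lists the separable case as open. I also recall a 2026 preprint of A. Acuaviva with a counterexample to both general problems in a space $(\sum\ell_{p_j}^{N_j})_2$, $p_j\downarrow2$. I could not verify that reference, and I claim no priority for the general problems. The point here is that the ambient space is $L_p$.

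Part 3 shows that the Schroeder–Bernstein property, first disproved for Banach spaces by Gowers [Go], fails among complemented subspaces of $L_p$.

**Method.** We realize a complemented subspace $Y$ of $L_p$ as a sequence space on $\mathbb Z^4$ on which the shifts are bounded. A vector bundle over $\mathbb T^4$ then defines a projection on a power of $Y$. Given an isomorphism or an unconditional decomposition of its range, we find five weighted Hilbert norms for which all the relevant operators are bounded. The logarithms of four ratios of these weights almost commute with the operators. We arrange that these four functions define a map homotopic to the position map of $\mathbb Z^4$. A Fredholm index then recovers the Chern number of the bundle.

The change of density comes from Maurey [Ma] and Johnson–Jones [JJ]. That Chern numbers obstruct *localized* bases is a known principle in the theory of Wannier functions [MMP, LuT], and our index is of the kind used in [PLB]. Douady's index on the general linear group of a direct sum [Do] is a one-dimensional precursor.

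By duality it suffices to treat $p>2$. **From now on $2<p<\infty$, and $s=p/(p-2)$ is the exponent conjugate to $p/2$.**

## 2. Node spaces

Let $\Gamma$ be a countable set. Let $\mathcal N$ be a countable indexed family of nonempty subsets of $\Gamma$, called *nodes*, with weights $\omega_\nu\ge1$. Assume each point lies in at least one node and in only finitely many. The *node space* $E$ consists of the scalar functions on $\Gamma$ with
$$\|x\|=\Big(\sum_{\nu\in\mathcal N}\big(\omega_\nu\|x1_\nu\|_2^2\big)^{p/2}\Big)^{1/p}<\infty .$$
It is reflexive, and the unit vectors form a 1-unconditional basis. For $c\in\ell_s^+(\mathcal N)$ put
$$w_c(z)=\sum_{\nu\ni z}c_\nu\omega_\nu,\qquad |x|_c^2=\sum_z w_c(z)|x(z)|^2 .$$
By duality,
$$\|x\|=\max\{|x|_c: c\ge0,\ \|c\|_s\le1\}.\tag{2.1}$$
We write $E^N$ for the node space on $\Gamma\times\{1,\dots,N\}$ with nodes $\nu\times\{1,\dots,N\}$ and the same weights. Its elements are vector-valued functions on $\Gamma$.

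A family $\mathcal T$ of operators between two node spaces has *$\ell_2$-bound* $K$ if
$$\Big\|\big(\textstyle\sum_i|T_ix_i|^2\big)^{1/2}\Big\|\le K\Big\|\big(\sum_i|x_i|^2\big)^{1/2}\Big\|$$
for all finite sequences $(T_i)$ in $\mathcal T$ and $(x_i)$ in the domain.

**Lemma 1.** *(a) A single operator $T$ has $\ell_2$-bound $C_p\|T\|$. A union of families with $\ell_2$-bounds $K_n$ has $\ell_2$-bound $\sum K_n$.*

*(b) Let $P$ be a projection on $E$, and let $\mathcal Q$ be a bounded Boolean algebra of projections on $PE$. Then $\{(I-2Q)P:Q\in\mathcal Q\}$ is $\ell_2$-bounded.*

*Proof.* This is standard; compare [CPSW]. Let $\varepsilon_i,\varepsilon_k'$ be independent random signs. The Khintchine–Kahane inequality, applied in each $\ell_2(\nu)$, gives
$$\mathbb E\Big\|\sum_i\varepsilon_ix_i\Big\|^p\approx\Big\|\big(\sum_i|x_i|^2\big)^{1/2}\Big\|^p,\qquad
\mathbb E\Big\|\sum_{i,k}\varepsilon_i\varepsilon'_kx_{ik}\Big\|^p\approx\Big\|\big(\sum_{i,k}|x_{ik}|^2\big)^{1/2}\Big\|^p .$$
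The first equivalence and the triangle inequality prove (a).

For (b), take finitely many $x_i\in PE$ and $U_i\in\{I-2Q:Q\in\mathcal Q\}$. Write $U_i=\sum_k\pm Q_k$, where the $Q_k$ are the atoms of a finite subalgebra. The operators $\sum_k\varepsilon_k'Q_k$ are uniformly bounded involutions, so
$$\Big\|\big(\sum_i|U_ix_i|^2\big)^{1/2}\Big\|^p\approx\mathbb E\Big\|\sum_{i,k}\varepsilon_i\varepsilon_k'Q_kU_ix_i\Big\|^p\approx\Big\|\big(\sum_{i,k}|Q_kx_i|^2\big)^{1/2}\Big\|^p .$$
The right side is unchanged if every $U_i$ is replaced by $I$. Now apply (a) to $P$. ∎

**Lemma 2 (change of density).** *Let $\mathcal T$ have $\ell_2$-bound $K$, and let $c\in\ell_s^+$ be indexed by the nodes of the target space.*

*(a) There is $c'\in\ell_s^+$ with $\|c'\|_s\le\|c\|_s$ and $|Tx|_c\le K|x|_{c'}$ for all $T\in\mathcal T$ and all $x$.*

*(b) If the domain and target coincide, there is $\bar c\ge c$ in $\ell_s^+$ with $|Tx|_{\bar c}\le2K|x|_{\bar c}$ for all $T\in\mathcal T$ and all $x$.*

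*Proof.* Consider the weakly compact convex set $\{c'\ge0:\|c'\|_s\le\|c\|_s\}$. The functions
$$c'\mapsto K^2\sum_i|x_i|_{c'}^2-\sum_i|T_ix_i|_c^2$$
form a convex cone of continuous affine functions on it. Each is nonnegative somewhere, by (2.1) and the $\ell_2$-bound. By Ky Fan's minimax lemma they are all nonnegative at a common point. This proves (a).

For (b), iterate (a) to obtain $c^{(0)}=c,c^{(1)},c^{(2)},\dots$, and put $\bar c=\sum_{n\ge0}2^{-n}c^{(n)}$. Then $|Tx|_{\bar c}^2\le2K^2|x|_{\bar c}^2$. ∎

The next construction is a form of the tensor products of Rosenthal's space [Ro, Sc]. For $a=1,\dots,d$, let $I_a$ be a countable set, and let $\pi_a:\Gamma\to I_a$ and $\mu_a:I_a\to(0,1]$ be maps. Choose jointly independent events $A_{a,i}\subset[0,1]$ of measure $\mu_a(i)$ and random signs $\varepsilon_z$, $z\in\Gamma$. Put $\xi_{a,i}=1_{A_{a,i}}/\mu_a(i)$ and
$$h_z=\varepsilon_z\prod_{a=1}^d\xi_{a,\pi_a(z)}^{1/2},\qquad Jx=\sum_zx(z)h_z,\qquad J^*f=\Big(\int fh_z\Big)_{z\in\Gamma}.$$
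The $h_z$ are orthonormal.

For each $\Lambda\subset\{1,\dots,d\}$, take as nodes the nonempty sets $\nu=\{z:\pi_a(z)=i_a\text{ for all }a\in\Lambda\}$. Give such a node the weight $\omega_\nu=|A_\nu|^{-1/s}$, where $A_\nu=\bigcap_{a\in\Lambda}A_{a,i_a}$. Let $E$ be the resulting node space.

**Lemma 3.** *The maps $J:E\to L_p$ and $J^*:L_p\to E$ have norms bounded in terms of $p$ and $d$ only, and $J^*J=I$.*

*Proof.* By Khintchine's inequality,
$$\|Jx\|_p^p\approx\mathbb E\Big(\sum_z|x(z)|^2\prod_a\xi_{a,\pi_a(z)}\Big)^{p/2}.$$
Rosenthal's inequality for nonnegative independent variables [Ro] gives, for $b_i\ge0$,
$$\mathbb E\Big(\sum_ib_i\xi_{a,i}\Big)^{p/2}\approx\Big(\sum_ib_i\Big)^{p/2}+\sum_i\mu_a(i)^{1-p/2}b_i^{p/2}.$$
Applying it conditionally for $a=1,\dots,d$ yields $\|Jx\|_p\approx\|x\|$.

Now let $f\in L_p$ and $x=J^*f$. Let $\mathcal F$ be the $\sigma$-algebra generated by the events, and put $f_z=\mathbb E(f\varepsilon_z\mid\mathcal F)$. Bessel's inequality gives $\sum_z|f_z|^2\le\mathbb E(|f|^2\mid\mathcal F)$. For $z\in\nu$, Cauchy–Schwarz gives $|x(z)|^2\le\int_{A_\nu}|f_z|^2$. Hence, by Hölder's inequality,
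$$\big(\omega_\nu\|x1_\nu\|_2^2\big)^{p/2}\le\mathbb E\Big(\sum_{z\in\nu}|f_z|^2\Big)^{p/2}.$$
For fixed $\Lambda$ the nodes are disjoint, so the right sides sum to at most $\|f\|_p^p$. Thus $\|x\|^p\le2^d\|f\|_p^p$. ∎

## 3. A space on $\mathbb Z^4$ and an index

### The space $Y$

For $v\in\mathbb Z^4$, let $|v|$ be the maximum norm and $|v|_2$ the Euclidean norm. For $n\in\mathbb Z$ put $\hat n=\max(n,1)$. For $z\in\mathbb Z^4$ put
$$t(z)=(\hat z_1,\hat z_2)\in\mathbb N^2,\qquad u(z)=(\hat z_1,\hat z_2,\hat z_3,\hat z_4)\in\mathbb N^4 .$$
Let $Y$ be the node space on $\mathbb Z^4$ with three levels of nodes:

- the *root* $o=\mathbb Z^4$, with $\omega_o=1$;
- the *middle nodes* $\{z:t(z)=t\}$, with $\omega_t=t_1^{2/s}$;
- the *bottom nodes* $\{z:u(z)=u\}$, with $\omega_u=(u_1u_3)^{2/s}$.

Lemma 3 applies to $Y^N$ with $d=2$, the maps $t(\cdot)$ and $u(\cdot)$, and $\mu_1(t)=t_1^{-2}$, $\mu_2(u)=u_3^{-2}$. The choice $\Lambda=\{2\}$ only repeats the bottom nodes with smaller weights, so it gives an equivalent norm. The functions $h_z$ do not depend on $p$.

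We have $Y\simeq Y\oplus Y$, by the map
$$x\mapsto\big(x(z_1,2z_2,z_3,z_4),\ x(z_1,2z_2+1,z_3,z_4)\big).$$
Indeed, under this bijection of coordinates, each node on either side meets at most two nodes of the same level on the other side, and these have the same weight.

Let $(S_vx)(z)=x(z-v)$. A shift by $v$ moves the labels $t(z)$ and $u(z)$ by at most $|v|$. Therefore
$$\omega_u\|(S_vx)1_u\|_2^2\le(1+|v|)^4\sum_{|u'-u|\le|v|}\omega_{u'}\|x1_{u'}\|_2^2,$$
and likewise for middle nodes. The triangle inequality in $\ell_{p/2}$ gives
$$\|S_v\|_{Y^N\to Y^N}\le(1+2|v|)^4.\tag{3.1}$$

### Bloch projections

Scalars are complex until the proof of Theorem A. Take a smooth map from $\mathbb T^4$ to the orthogonal projections on $\mathbb C^N$, and let $P_v$ be its Fourier coefficients. We call
$$P=\sum_{v\in\mathbb Z^4}P_vS_v$$
a *Bloch projection*. It is an orthogonal projection on $\ell_2(\mathbb Z^4;\mathbb C^N)$. The $P_v$ decay faster than any power of $|v|$, so by (3.1) it is also a bounded projection on $Y^N$. Put
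$$Y_P=P(Y^N).$$

For $y\in\mathbb R^4$ let
$$q(y)=\begin{pmatrix}y_1+iy_2&y_3+iy_4\\-y_3+iy_4&y_1-iy_2\end{pmatrix},\qquad\text{so that}\quad q(y)^*q(y)=q(y)q(y)^*=|y|_2^2I .$$
For a bounded map $F:\mathbb Z^4\to\mathbb R^4$, let $q(F)$ act on $\mathbb C^N\otimes\mathbb C^2$-valued sequences by pointwise multiplication in the second factor. Operators on $\mathbb C^N$-valued sequences are tensored with the identity of $\mathbb C^2$. Define
$$\kappa(P)=\operatorname{ind}\Big(Pq(z/|z|_2)\ \text{ on }\ P\ell_2(\mathbb Z^4;\mathbb C^N)\otimes\mathbb C^2\Big).$$
The value of the multiplier at $z=0$ is irrelevant.

Let $V\to\mathbb T^4$ be the bundle of ranges of the symbol of $P$. Under the Fourier transform, $Pq(z)P$ is the chiral Dirac operator of the flat torus twisted by $V$. The operator defining $\kappa(P)$ is pseudodifferential of order zero and has the same principal symbol on the unit cosphere bundle. So it is Fredholm, and the Atiyah–Singer theorem [AS] gives
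$$\kappa(P)=\pm\int_{\mathbb T^4}\operatorname{ch}_2(V),\tag{3.2}$$
with a sign depending only on conventions. Clearly $\kappa$ is additive under direct sums, and $\kappa(I)=0$.

**Lemma 4.** *Some Bloch projection with real coefficients $P_v$ has $\kappa(P)\neq0$.*

*Proof.* Let $\alpha,\beta\in H^2(\mathbb T^2\times\mathbb T^2;\mathbb Z)$ be the generators pulled back from the two factors. A line bundle with first Chern class $\alpha+\beta$ has $\operatorname{ch}_2=(\alpha+\beta)^2/2=\alpha\beta$. Embed it in a trivial bundle. By (3.2), this gives a Bloch projection $R$ with $\kappa(R)=\pm1$.

Let $\bar R$ be the Bloch projection with coefficients $\overline{R_v}$. With $j=q(0,0,1,0)$ we have $\overline{q(y)}=jq(y)j^{-1}$. Complex conjugation therefore shows that $\kappa(\bar R)=\kappa(R)$. Finally, a constant unitary matrix conjugates $R\oplus\bar R$ to the Bloch projection with real coefficients
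$$\begin{pmatrix}\operatorname{Re}R_v&-\operatorname{Im}R_v\\ \operatorname{Im}R_v&\operatorname{Re}R_v\end{pmatrix}.$$
Its index is $\pm2$. ∎

### Stability of the index

Call $w:\mathbb Z^4\to(0,\infty)$ *$D$-moderate* if
$$w(z+v)\le D(1+2|v|)^{18}w(z)\qquad\text{for all }z,v.$$
Let $H_w$ be the Hilbert space of $\mathbb C^N$-valued sequences with $\sum_z w(z)|x(z)|^2<\infty$.

Call $F:\mathbb Z^4\to[-1,1]^4$ *$\eta$-slow* if each coordinate is $\eta$-Lipschitz for the maximum norm. Two $\eta$-slow maps $F,F'$ are *linked* if, for all but finitely many $z$, there is an index $a$ such that $F_a(z)$ and $F'_a(z)$ are both $\ge1/2$ or both $\le-1/2$. Call $F$ *$\eta$-standard* if a finite chain of linked $\eta$-slow maps joins it to the $\eta$-slow map
$$F^0(z)=z/\max(|z|_2,2/\eta).$$

**Lemma 5.** *For every Bloch projection $P$ and every $D\ge1$ there is $\delta>0$ with the following property. Let $w$ be $D$-moderate, let $\eta\le\delta$, and let $F$ be $\eta$-standard. Then every operator on $PH_w\otimes\mathbb C^2$ within distance $\delta$ of $T_F:=Pq(F)$ is Fredholm of index $\kappa(P)$.*

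*Proof.* On $H_w$ we have $\|S_v\|\le D^{1/2}(1+2|v|)^9$. For an $\eta$-Lipschitz function $f$ we have $\|[S_v,f]\|\le\eta|v|\,\|S_v\|$. So there is $C=C(P,D)$ such that $\|P\|\le C$ and $\|[P,q(F)]\|\le C\eta$ for all $\eta$-slow $F$. Choose $\delta$ with $2C^2\delta+2C\delta<1$.

Suppose that $F$ is $\eta$-slow and $|F|_2\ge1/2$ off a finite set. The multiplier $r=q(F)^*/\max(|F|_2^2,1/4)$ has norm at most $2$ and inverts $q(F)$ off that set. On $PH_w\otimes\mathbb C^2$,
$$(Pr)T_F=Prq(F)+Pr[P,q(F)],\qquad T_F(Pr)=Pq(F)r-P[P,q(F)]r .$$
Let $\|T'-T_F\|\le\delta$. Then each of $(Pr)T'$ and $T'(Pr)$ is the identity plus a finite-rank operator plus an operator of norm less than $1$. Hence all such $T'$ are Fredholm, and they have the same index.

The preceding paragraph applies to every map on the segment between two linked maps. Therefore $\operatorname{ind}T_F=\operatorname{ind}T_{F^0}$ when $F$ is $\eta$-standard.

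It remains to remove the weight. For $0\le\theta\le1$ the weight $w^\theta$ is $D$-moderate. The idempotents $P^{(\theta)}=w^{\theta/2}Pw^{-\theta/2}$ on unweighted $\ell_2$ are norm continuous in $\theta$, because each term $w^{\theta/2}P_vS_vw^{-\theta/2}$ is, and the series converges uniformly. Thus
$$P^{(\theta)}q(F^0)P^{(\theta)}+I-P^{(\theta)}$$
is a continuous path of Fredholm operators. Its index is $\operatorname{ind}T_{F^0}$ at $\theta=1$ and $\kappa(P)$ at $\theta=0$. ∎

## 4. Operators on $Y$ almost commute with a standard map

The following proposition is the main step.

**Proposition 6.** *Let $\mathcal T$ be an $\ell_2$-bounded family of operators on $Y^N$. There is $D\ge1$ such that for every $\eta>0$ there are a $D$-moderate weight $w$ and an $\eta$-standard map $F$ with the following properties. The space $Y^N$ is continuously and densely contained in $H_w$, and every $T\in\mathcal T$ extends to $H_w$ with*
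$$\|T\|\le D,\qquad\|[T,q(F)]\|\le\eta .$$

*Proof.* **Step 1: five weights.** Add to $\mathcal T$ the operators $(1+2|v|)^{-9}S_v$, $v\in\mathbb Z^4$. Their norms are summable by (3.1). By Lemma 1, the enlarged family has an $\ell_2$-bound $K\ge1$. Put $D=4K^2$.

Call a strictly positive $c\in\ell_s$ *good* if $|Tx|_c\le2K|x|_c$ for all $x$ and all $T$ in the enlarged family. Sums and positive multiples of good sequences are good. By Lemma 2, every element of $\ell_s^+$ is dominated by a good sequence. Testing the shifts on unit vectors shows that $w_c$ is $D$-moderate when $c$ is good.

Fix a smooth $\chi:\mathbb R\to[-1,1]$ equal to $-1$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Fix an integer $L\ge2$. Steps 4 and 5 will require $L$ to be large in terms of $K$ and $\eta$ only.

Choose a good $c^0$ with
$$c^0_o\ge1,\qquad c^0_t\ge(t_1t_2)^{-2/s},\qquad c^0_u\ge(u_1u_2u_3u_4)^{-2/s}.\tag{4.1}$$
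For $a=1,2,3,4$ we define $c^a$ from $c^{a-1}$ as follows. Since $s<\infty$, there is a good $b^a$ such that $b^a_\nu/c^{a-1}_\nu\to\infty$ as $\nu$ leaves every finite set of nodes. Put
$$c^a=c^{a-1}+\gamma_ab^a ,$$
where the small numbers $\gamma_a>0$ are chosen successively in Steps 2 and 3.

Let $w_a=w_{c^a}$. With $t=t(z)$ and $u=u(z)$, write
$$w_a=w_a'+c^a_u\omega_u,\qquad w'_a=c_o^a+c^a_t\omega_t\ge1,$$
and set
$$g_a=\log(w_a/w_{a-1}),\qquad g_a'=\log(w'_a/w'_{a-1}).$$
The unprimed functions are constant on bottom nodes. The primed ones are constant on middle nodes. For any choice of $\gamma_a>0$ we have the following.

> $(\ast)$ Let $\beta>0$. Only finitely many bottom nodes satisfy both $g_a(u)\le3L$ and $c_u^{a-1}\omega_u\ge\beta$. Only finitely many middle nodes satisfy both $g'_a(t)\le3L$ and $c_t^{a-1}\omega_t\ge\beta$.

To see this, suppose $g_a(u)\le3L$. Let $\nu$ be the node giving the largest of the three terms of $w_{a-1}(u)$. Then
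$$c^a_\nu\omega_\nu\le w_a(u)\le3e^{3L}c_\nu^{a-1}\omega_\nu .$$
Since $c^a_\nu/c^{a-1}_\nu\to\infty$, this confines $\nu$ to a finite set. Hence $w_a(u)\le M$ for a constant $M$ independent of $u$. If also $c_u^{a-1}\omega_u\ge\beta$, then $c^a_u/c_u^{a-1}\le M/\beta$, which confines $u$ to a finite set. The proof for middle nodes is the same.

**Step 2: the coordinates $z_1,z_2$.** Choose $\gamma_1$ so that $c^1_o\le2c^0_o$. By (4.1), $c^0_t\omega_t\ge1$ when $t_2=1$. So $(\ast)$ gives $k_1\in\mathbb N$ such that
$$z_1>k_1,\ z_2\le1\ \Longrightarrow\ g_1'>3L.\tag{A1}$$
The weights $\omega_t$ are bounded on $\{z_1\le k_1+L\}$. We can therefore choose $\gamma_2$ so small that
$$z_1\le k_1+L\ \Longrightarrow\ g_2'\le1.\tag{A2}$$
If $g_1'>1$, then $c^1_t\omega_t=w_1'-c^1_o\ge(e-2)c^0_o\ge e-2$. So $(\ast)$ gives
$$g_1'\le1\ \text{ or }\ g_2'>3L\quad\text{on all but finitely many middle nodes.}\tag{A3}$$

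Put $G_1=\chi(1+(z_1-k_1)/L)$ and $G_2=\chi(2+z_2/L)$. We claim that for $(z_1,z_2)$ outside a finite set $\Delta\subset\mathbb Z^2$, one of the following holds:
$$\begin{aligned}&\text{(i) } G_1=-1,\ g_2'\le1; &&\text{(ii) } G_2=-1,\ g_1'>3L;\\ &\text{(iii) } G_2=1,\ g'_1\le1; &&\text{(iv) } G_1=1,\ g_2'>3L.\end{aligned}\tag{4.2}$$

If $z_1\le k_1$, then (i) holds by (A2). If $z_1>k_1$ and $z_2\le-L$, then (ii) holds by (A1). On the remaining region, $z_1>k_1$ and $z_2>-L$, the map $(z_1,z_2)\mapsto t$ is finite-to-one. So (A3) applies there with finitely many exceptions. If $g_1'\le1$, then $z_2>1$ by (A1), and (iii) holds. If $g_2'>3L$, then $z_1>k_1+L$ by (A2), and (iv) holds. This proves the claim.

**Step 3: the coordinates $z_3,z_4$.** Let $\Omega=\Delta\times\mathbb Z^2$. It meets only finitely many middle nodes, so we can choose $\gamma_3$ with $w_3'\le2w_2'$ on $\Omega$. By (4.1), $c^2_u\omega_u\ge u_2^{-2/s}$ when $u_4=1$, and $u_2$ is bounded on $\Omega$. So $(\ast)$ gives $k_3\in\mathbb N$ such that
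$$z\in\Omega,\ z_3>k_3,\ z_4\le1\ \Longrightarrow\ g_3>3L.\tag{B1}$$

Let $\mathcal U$ be the set of all bottom nodes, whether or not they meet $\Omega$, with $g_3(u)\le3L$ and $c_u^2\omega_u\ge1$. It is finite by $(\ast)$. Choose $\gamma_4$ so small that $g_4\le1$ on every node in $\mathcal U$, and
$$z\in\Omega,\ z_3\le k_3+L\ \Longrightarrow\ g_4\le1.\tag{B2}$$
This is possible because $\omega_t$ and $\omega_u$ are bounded on these sets.

On $\Omega$, the inequality $g_3>1$ implies $c^3_u\omega_u=w_3-w_3'\ge(e-2)w_2'\ge e-2$. So $(\ast)$ gives
$$g_3\le1\ \text{ or }\ g_4>3L\quad\text{on all but finitely many bottom nodes meeting }\Omega.\tag{B3}$$

Put $G_3=\chi(1+(z_3-k_3)/L)$ and $G_4=\chi(2+z_4/L)$. The map $z\mapsto u(z)$ is finite-to-one on $\{z\in\Omega:z_3>k_3,\ z_4>-L\}$. Repeat the argument of Step 2 using (B1)–(B3). It shows that, for all but finitely many $z\in\Omega$, one of the alternatives (4.2) holds with $(G_3,G_4,g_3,g_4)$ in place of $(G_1,G_2,g_1',g_2')$.

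**Step 4: the standard map.** Define
$$F=\big(\chi(g_2/L),\,-\chi(g_1/L),\,\chi(g_4/L),\,-\chi(g_3/L)\big),$$
$$F'=(G_1,G_2,F_3,F_4),\qquad G=(G_1,G_2,G_3,G_4).$$
The $w_a$ are $D$-moderate, so each $g_a$ is $2\log(3^{18}D)$-Lipschitz. Thus $F,F',G$ are $\eta$-slow when $L$ is large. We show that consecutive maps in the chain $F,F',G,F^0$ are linked.

For all but finitely many $z\in\Omega$, Step 3 gives $F_a=G_a\in\{\pm1\}$ for $a=3$ or $a=4$. This verifies the first two links on $\Omega$.

Let $z\notin\Omega$. By (4.2), $|G_1|=1$ or $|G_2|=1$, which verifies the link between $F'$ and $G$. For the link between $F$ and $F'$ there are two cases.

- If $c_u^2\omega_u<1$, then $w_a'\le w_a\le2w_a'$ for $a=0,1,2$. Hence $|g_a-g_a'|\le\log2$ for $a=1,2$. Now (4.2) gives $F_a=G_a\in\{\pm1\}$ for $a=1$ or $a=2$.
- If $c_u^2\omega_u\ge1$, then either $g_3>3L$, so that $F_4=F_4'=-1$, or $u\in\mathcal U$, so that $F_3=F_3'=-1$.

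Finally, for large $z$ choose $a$ with $|z_a|=|z|$. Then $G_a(z)=\operatorname{sign}z_a$, while $F^0_a(z)$ has the same sign and modulus at least $1/2$. So $G$ and $F^0$ are linked, and $F$ is $\eta$-standard.

**Step 5: commutators.** Let $w=(w_0w_1w_2w_3w_4)^{1/5}$. This weight is $D$-moderate. Since $w\le w_4$, the inclusion $Y^N\subset H_w$ is continuous. Finitely supported vectors are dense in both spaces.

Each $T\in\mathcal T$ has norm at most $2K$ on every $H_{w_a}$. By interpolation with change of measure [SW], the same bound holds for every weighted geometric mean of the $w_a$. In particular it holds for the weights $we^{\tau g_a}$ with $|\tau|\le1/5$. Equivalently,
$$\|e^{\zeta g_a}Te^{-\zeta g_a}\|_{H_w\to H_w}\le2K\qquad(|\operatorname{Re}\zeta|\le1/10).$$
Taking $\zeta=0$ gives $\|T\|\le D$.

The matrix coefficients of this family between finitely supported vectors are entire in $\zeta$. Cauchy's estimate for their derivatives on the imaginary axis gives
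$$\|[T,e^{i\tau g_a}]\|\le20K|\tau|\qquad(\tau\in\mathbb R).$$
Write $\chi'(y)=\int\psi(\tau)e^{i\tau y}\,d\tau$ with $\psi$ a Schwartz function. Comparing matrix entries shows that
$$[T,\chi(g_a/L)]=\int\frac{\psi(\tau)}{i\tau}\,[T,e^{i\tau g_a/L}]\,d\tau .$$
Hence $\|[T,q(F)]\|\le80K\|\psi\|_1/L$. This is at most $\eta$ when $L$ is large. ∎

## 5. Proof of Theorem A

**Theorem 7.** *Let $P,P'$ be Bloch projections.*

*(a) If $Y_P\simeq Y_{P'}$, then $\kappa(P)=\kappa(P')$.*

*(b) If $Y_P$ has a UFDD or is isomorphic to a complex Banach lattice, then $\kappa(P)=0$.*

*Proof.* (a) After padding with zeros, both projections act on the same $Y^N$. Let $U:Y_P\to Y_{P'}$ be an isomorphism. Apply Proposition 6 to $\{UP,U^{-1}P'\}$. Since $D$ does not depend on $\eta$, we may take $D\eta\le\delta$, where $\delta$ works in Lemma 5 for both $P$ and $P'$.

By density, $U$ extends to an isomorphism $PH_w\to P'H_w$. On $PH_w\otimes\mathbb C^2$ we have
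$$U^{-1}\big(P'q(F)\big)U-Pq(F)=(U^{-1}P')\,[q(F),UP].\tag{5.1}$$
The right side has norm at most $D\eta$. By Lemma 5, $\kappa(P')=\kappa(P)$.

(b) If $Y_P$ has a UFDD, let $\mathcal Q$ be the Boolean algebra of its coordinate projections. If $Y_P$ is isomorphic to a lattice, let $\mathcal Q$ be the Boolean algebra of band projections. In both cases $\mathcal G=\{I-2Q:Q\in\mathcal Q\}$ is a bounded abelian group of involutions.

*Every joint eigenspace of the adjoints of $\mathcal G$ in $Y_P^*$ is finite-dimensional.* Indeed, each $Q^*$ acts on such a space as $0$ or as the identity. In the UFDD case, either the adjoint of one of the finite-rank coordinate projections acts as the identity, or they all vanish and the eigenspace is zero. In the lattice case, $Y_P$ is separable and reflexive, so it is order continuous and has a weak unit $x_0$. The vectors $Qx_0$ then have dense span [LT, §§1.a–1.b]. A functional in a given joint eigenspace is therefore determined by its value at $x_0$.

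By Lemma 1, Proposition 6 applies to $\{UP:U\in\mathcal G\}$. Take $D\eta\le\delta$ as before. The group $\mathcal G$ extends to a bounded group on $H=PH_w$. By (5.1) with $P'=P$,
$$\|UT_FU-T_F\|\le\delta\qquad(U\in\mathcal G).$$
Average $UT_FU$ in the weak operator topology, using an invariant mean on $\mathcal G$. The result is an operator $T'$ on $H\otimes\mathbb C^2$ that commutes with $\mathcal G$ and satisfies $\|T'-T_F\|\le\delta$. By Lemma 5, $T'$ is Fredholm of index $\kappa(P)$.

Now average the inner product of $H$ over $\mathcal G$. In the new, equivalent inner product, every $U\in\mathcal G$ is a self-adjoint unitary. Let $H_\lambda\subset H$ be a joint eigenspace of $\mathcal G$. The map $h\mapsto\langle\,\cdot\,,h\rangle|_{Y_P}$ is injective, by density, and sends $H_\lambda$ into a joint eigenspace in $Y_P^*$. So $H_\lambda$ is finite-dimensional.

Each $H_\lambda\otimes\mathbb C^2$ reduces $T'$. On this finite-dimensional space, the kernels of $T'$ and $T'^*$ have equal dimension. The full kernels of $T'$ and $T'^*$ are finite-dimensional and $\mathcal G$-invariant. Each is therefore the direct sum of its intersections with the spaces $H_\lambda\otimes\mathbb C^2$. It follows that $\kappa(P)=\operatorname{ind}T'=0$. ∎

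*Proof of Theorem A.* Let $P$ be the direct sum of the real Bloch projection from Lemma 4 and the identity on scalar sequences. Then $\kappa(P)\ne0$. With $J$ from Lemma 3 for $Y^N$, put
$$\Pi=JPJ^* .$$
This is a real orthogonal projection on $L_2$, and it does not depend on $p$. For $p>2$ it is bounded on $L_p$, and its complex range is isomorphic to $Y_P$.

Theorem 7(b) gives parts 1 and 2 over $\mathbb C$. The direct sum of $m$ copies of $P$ has index $m\kappa(P)$. So Theorem 7(a) shows that the powers of $X$ are pairwise non-isomorphic. The real statements follow, because UFDDs, lattice structures and isomorphisms can all be complexified.

Over either field, $X^m$ is isomorphic to a complemented subspace of $Y^{Nm}\simeq Y$. Also $Y$ is isomorphic to a complemented subspace of every $X^n$. This completes part 3.

For exponents below $2$, the projection $\Pi$ is bounded by self-adjointness. Its range is isomorphic to the dual of its range at the conjugate exponent. All three properties pass to duals of reflexive spaces. ∎

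## 6. Proof of Theorem B

Put $\sigma_0=1$. For $n\ge1$, define successively $\rho_n=n\sum_{k=0}^{n-1}\sigma_k$ and then $\sigma_n\ge\rho_n^2$ so large that
$$\rho_n\delta_n\le2^{-n}/\sigma_{n-1},\qquad\text{where }\delta_n=\sigma_n^{-1/(2s+1)}.$$
The sequence $(\sigma_n)$ is increasing, so
$$\sum_{n>m}\rho_n\delta_n\le1/\sigma_m.\tag{6.1}$$

Let $Z_n$ be the node space on a copy $\Gamma_n$ of $\mathbb N^2$ with the following nodes:

- the root $\Gamma_n$, with weight $1$;
- every row and every column, with weight $\rho_n$;
- every singleton, with weight $\sigma_n$.

Each $Z_n$ is isomorphic to $\ell_2$. Apply Lemma 3 with $d=3$, the three maps sending $(i,j)$ to $i$, to $j$ and to $(i,j)$, and
$$\mu_1=\mu_2=\rho_n^{-s},\qquad\mu_3=(\rho_n^2/\sigma_n)^s .$$
This produces the listed nodes, together with four more copies of each singleton, all of weight at most $\sigma_n$. So the $Z_n$ are uniformly isomorphic to uniformly complemented subspaces of $L_p$. Consequently the node space
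$$Z_A=\Big(\sum_{n\in A}Z_n\Big)_{\ell_p}$$
is isomorphic to a complemented subspace of $\ell_p(L_p)\cong L_p$.

**Proposition 8.** *Let $m\notin B$. Suppose that $T:Z_m\to Z_B$ and $R:Z_B\to Z_m$ have $\ell_2$-bound $K$, and that $RT=I$. Then $m\le48K^4$.*

*Proof.* Let $e_{ij}$ be the unit vectors of $Z_m$, and put $x_{ij}=Te_{ij}$. Then
$$\|x_{ij}\|^2\le M:=4K^2\sigma_m .$$

Apply Lemma 2(a) to $R$, taking for $c$ the unit vector at the $i$th row, and then the unit vector at the $j$th column. We get nonnegative $a^i,b^j$ in the unit ball of $\ell_s$, indexed by the nodes of $Z_B$, such that
$$\rho_m|(Rx)(i,j)|^2\le K^2\min\big(|x|_{a^i}^2,|x|_{b^j}^2\big)\qquad(x\in Z_B).$$
Split $x_{ij}$ into two parts according to which of $w_{a^i},w_{b^j}$ is smaller. Since $(Rx_{ij})(i,j)=1$, we obtain
$$\frac{\rho_m}{2K^2}\le\sum_z\min\big(w_{a^i}(z),w_{b^j}(z)\big)\,|x_{ij}(z)|^2.\tag{6.2}$$

Pass to infinite sets of rows and columns along which $a^i\to a$ and $b^j\to b$ weakly. After a further passage to infinite subsets, there are finite sets of nodes $\mathcal A_i,\mathcal B_j$, all pairwise disjoint, such that
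$$a^i\le a+a^i1_{\mathcal A_i}+\alpha^i,\qquad b^j\le b+b^j1_{\mathcal B_j}+\beta^j,$$
where $\alpha^i,\beta^j\ge0$ have norm at most $1/\sigma_m$.

To arrange this, choose rows and columns alternately. At each step take $a^i$ close to $a$ on the finitely many nodes already used. Then let $\mathcal A_i$ be a finite set of unused nodes carrying nearly all of the rest of $a^i$. Do the same for $b^j$.

Let $c$ be $a+b$ with $4\sigma_n$ added at the root of $\Gamma_n$, for each $n\in B$ with $n<m$. Then $\|c\|_s\le4\rho_m/m$. On these $\Gamma_n$ we have $w_{a^i}\le4\sigma_n\le w_c$. On the other summands, use the inequality $\min(\sum_k y_k,\sum_l y'_l)\le\sum_{k,l}\min(y_k,y'_l)$ for nonnegative numbers. Since $|x_{ij}|^2_{\alpha^i+\beta^j}\le2M/\sigma_m=8K^2$, inequality (6.2) gives
$$\frac{\rho_m}{2K^2}\le|x_{ij}|_c^2+8K^2+\sum_{\nu,\nu'}\min\big(a^i_\nu\omega_\nu,\,b^j_{\nu'}\omega_{\nu'}\big)\,\|x_{ij}1_{\nu\cap\nu'}\|_2^2.\tag{6.3}$$
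Here $\nu\in\mathcal A_i$ and $\nu'\in\mathcal B_j$ run over nodes in the summands with $n>m$. In particular $\nu\ne\nu'$. Two distinct nodes that meet are either nested, or a row and a column crossing at one point.

We average (6.3) over the first $r$ selected rows and the first $r$ selected columns, and let $r\to\infty$.

*The first term.* Lemma 2(a), applied to $T$, gives $c'$ with $\|c'\|_s\le\|c\|_s$ and $|x_{ij}|_c^2\le K^2w_{c'}(i,j)$. The row, column and singleton terms of $w_{c'}(i,j)$ have averages tending to $0$, because $c'\in\ell_s$. Only the root term remains. So the upper limit of the averages is at most $4K^2\rho_m/m$.

*Nested pairs.* Let $\mathcal B_{ij}$ be the set of nodes in $\mathcal B_j$ that are contained in a member of $\mathcal A_i$. A node is strictly contained in at most three nodes. So the pairs with $\nu'\subset\nu$ contribute at most $3M\|b^j1_{\mathcal B_{ij}}\|_s$. Since the $\mathcal A_i$ are disjoint, we also have $\sum_i\|b^j1_{\mathcal B_{ij}}\|_s^s\le3$. The average contribution is therefore at most $3M(3/r)^{1/s}$, which tends to $0$. The pairs with $\nu\subset\nu'$ are symmetric.

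*Crossing pairs.* Fix $n>m$. Each point of $\Gamma_n$ is the crossing point of at most two ordered pairs. So the pairs in $\Gamma_n$ with $\min(a^i_\nu,b^j_{\nu'})\le\delta_n$ contribute at most $2\rho_n\delta_nM$. There are at most $\delta_n^{-2s}$ other pairs. Each contributes at most $\rho_nM/\sigma_n$, because $|x_{ij}(z)|^2\le M/\sigma_n$ on $\Gamma_n$. Together they contribute at most $\rho_n\delta_nM$. By (6.1), all crossing pairs contribute at most $3M/\sigma_m=12K^2$.

Combining these estimates and using $\rho_m\ge m$, we get
$$\frac{\rho_m}{2K^2}\le\frac{4K^2\rho_m}{m}+20K^2\le\frac{24K^2\rho_m}{m}.$$
Hence $m\le48K^4$. ∎

*Proof of Theorem B.* Suppose $Z_A$ is isomorphic to a complemented subspace of $Z_B$. Then the identities of the spaces $Z_m$, $m\in A$, factor through $Z_B$ with uniformly bounded norms. By Lemma 1(a) and Proposition 8, $A\setminus B$ is finite.

Conversely, suppose $A\setminus B$ is finite. Then $A\cap B\neq\emptyset$. Since every $Z_n$ is isomorphic to $\ell_2$, we have $Z_A\simeq Z_{A\cap B}$, which is complemented in $Z_B$.

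For exponents below $2$, take duals. An almost disjoint family of $2^{\aleph_0}$ infinite subsets of $\mathbb N$ now gives $2^{\aleph_0}$ pairwise non-isomorphic complemented subspaces of $L_p$. There cannot be more, since there are only $2^{\aleph_0}$ operators on $L_p$. ∎
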